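# Nash estimates for the linearized Schrödinger system and uniform regularity of Sinkhorn's algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided kernel bounds and Hölder estimates for the linearized Schrödinger system of quadratic entropic optimal transport. They hold up to the boundary and uniformly in the regularization parameter $\varepsilon$, for arbitrary bounded convex domains and measurable densities bounded above and below. We deduce that Sinkhorn's algorithm regularizes every initial potential and converges in $C^{1,\beta}$ like $e^{-ck\varepsilon}$. We also show that it contracts Hilbert's metric at this rate, and that the potentials are Lipschitz functions of the densities. All constants are independent of $\varepsilon$.

## 1. Introduction

Let $X,Y\subset\mathbb R^n$ be convex bodies, and let $\mu=f\,dx$ and $\nu=g\,dy$ be probability measures on them with measurable densities satisfying
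$$0<\lambda\le f\le\Lambda,\qquad \lambda\le g\le\Lambda. \tag{1.1}$$
For $\varepsilon>0$ set
$$\mathcal L_\mu u(y)=\varepsilon\log\int e^{(\langle x,y\rangle-u(x))/\varepsilon}d\mu(x),\qquad \mathcal L_\nu v(x)=\varepsilon\log\int e^{(\langle x,y\rangle-v(y))/\varepsilon}d\nu(y).$$
The coupling of $\mu$ and $\nu$ that minimizes $\int\frac12|x-y|^2d\pi+\varepsilon H(\pi|\mu\otimes\nu)$ has density $\varrho=e^{(\langle x,y\rangle-u(x)-v(y))/\varepsilon}$ with respect to $\mu\otimes\nu$. The convex potentials $u,v$ solve the *Schrödinger system* $v=\mathcal L_\mu u$, $u=\mathcal L_\nu v$.

Baasandorj, Di Marino and Gerolin [1] proved that $u$ is bounded in $C^{1,\beta}_{\rm loc}$ uniformly in $\varepsilon$. This controls a single solution. Its dependence on the data, and the behaviour of the algorithm that computes it, are governed by the linearized system, that is, by the Markov operators
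$$P\psi(x)=\int\varrho\,\psi\,d\nu,\qquad P^*\phi(y)=\int\varrho\,\phi\,d\mu,\qquad Q=PP^*.$$
Formally, $(Q-I)/\varepsilon$ tends to the linearized Monge–Ampère operator $f^{-1}\operatorname{div}(f(D^2u)^{-1}\nabla\,\cdot)$, which under (1.1) may be both degenerate and singular. We develop a De Giorgi–Nash–Moser theory for $Q$ that is uniform in $\varepsilon$. The distance and volume adapted to $Q$ are
$$\delta(x,x')=u(x')-u(x)-\langle\nabla u(x),x'-x\rangle,\qquad V(x,s)=\mu(\{x':\delta(x,x')\le s\}).$$

To cover the algorithm we let the target vary. Call $\nu_1,\dots,\nu_j$ *admissible* if each $\nu_i$ satisfies (1.1) and the potentials $u_i$ of $(\mu,\nu_i)$ satisfy $\operatorname{osc}(u_{i+1}-u_i)\le\Lambda\varepsilon$. Constant sequences are admissible. Let $Q_i$ be the operator of $(\mu,\nu_i)$, and let $p_j(x,x')$ be the kernel of $Q_j\cdots Q_1$ with respect to $\mu$. Our main result is the following.

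**Theorem 1.1.** *Let $\varepsilon>0$, let $\nu_1,\dots,\nu_j$ be admissible, put $t=j\varepsilon$, and let $\delta,V$ be those of $u_j$. For all $x,x'\in X$ and $N,R\ge1$:*

1. $p_j(x,x')\le C_N\,V(x,t)^{-1}\big(1+\delta(x,x')/t\big)^{-N}$.
2. $p_j(x,x')\ge c_R\,V(x,t)^{-1}$ *whenever* $\delta(x,x')\le Rt$.
3. *If $\phi_0$ is bounded and $\phi_i=Q_i\phi_{i-1}$, then for $0\le l\le j$*
$$|\phi_j(x)-\phi_l(x')|\le C\Big(\frac{(1+j-l)\varepsilon+\delta(x,x')}{t}\Big)^{\beta}\operatorname{osc}\phi_0 .$$

*The constants and $\beta>0$ depend only on $n,\lambda,\Lambda$ and the indicated parameter.*

Sinkhorn's algorithm starts from any $u_0\in C(X)$ and iterates $\mathcal S=\mathcal L_\nu\mathcal L_\mu$:
$$v_k=\mathcal L_\mu u_k,\qquad u_{k+1}=\mathcal L_\nu v_k,\qquad h_k=e^{(u_{k+1}-u_k)/\varepsilon}.$$
The plan defined by $(u_k,v_k)$ has marginals $h_k\mu$ and $\nu$, so $h_k-1$ is the relative marginal error. In the next statements the constants may depend on $X$ and $Y$, but never on $\varepsilon$ or $u_0$.

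**Theorem 1.2.** *Assume (1.1) and $\varepsilon\le1$. For $k\ge1$ and $\tau=\min(1,k\varepsilon)$,*
$$c\,\tau^{n}\le h_k\le C\tau^{-n}.\tag{1.2}$$
*The iterates converge to a Schrödinger potential $u_\infty$. For each $t_0>0$ there are $\beta,c,C>0$ such that, whenever $k\ge\max(4,t_0/\varepsilon)$,*
$$\|\nabla u_k\|_{C^\beta(X)}\le C,\qquad \|h_k-1\|_{C^\beta(X)}+\|u_k-u_\infty\|_{C^{1,\beta}(X)}\le Ce^{-ck\varepsilon}.$$

For contraction in Hilbert's metric, one regular marginal is enough and the cost need not be quadratic.

**Theorem 1.3.** *Let $\mu$ be as in (1.1), and let $\nu$ be any probability measure on a compact metric space $Y$. Replace $\langle x,y\rangle$ by a continuous function $b(x,y)$ that is $L$-Lipschitz and $L$-semiconvex in $x$. There are $c,C>0$, depending only on $X,\lambda,\Lambda,L$, such that for $\varepsilon\le1$, $k\ge1$ and $u_0,\tilde u_0\in C(X)$,*
$$\|h_k-1\|_\infty\le C\min(1,k\varepsilon)^{-n}e^{-ck\varepsilon},\qquad \operatorname{osc}(\mathcal S^ku_0-\mathcal S^k\tilde u_0)\le2e^{-ck\varepsilon}\operatorname{osc}(u_0-\tilde u_0).$$

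**Theorem 1.4.** *Let $p>n$. There are $\beta,C>0$ such that the potentials $u,\tilde u$ of any two pairs $(f,g)$, $(\tilde f,\tilde g)$ obeying (1.1) satisfy*
$$\min_{a\in\mathbb R}\|u-\tilde u-a\|_{C^\beta(X)}\le C\big(\|f-\tilde f\|_{L^p}+\|g-\tilde g\|_{L^p}\big)$$
*for all $\varepsilon\in[0,1]$. For $\varepsilon=0$ the potentials are those of Brenier.*

The estimates also give regularity for the parabolic Monge–Ampère equation with arbitrary initial data. Put $u_0^*(y)=\max_X(\langle\cdot,y\rangle-u_0)$ and $u_0^{**}(x)=\max_Y(\langle x,\cdot\rangle-u_0^*)$.

**Corollary 1.5.** *Assume (1.1). There is a unique $u\in C([0,\infty)\times X)\cap C^1((0,\infty)\times X)$, convex in $x$, such that $u(0)=u_0^{**}$ and $(\nabla u)_\#(e^{\partial_tu}\mu)=\nu$ for $t>0$. The functions $\partial_tu$ and $\nabla u$ are Hölder continuous on each $[t_0,\infty)\times X$ with $t_0>0$. As $\varepsilon\to0$ and $k\varepsilon\to t>0$, we have $\nabla u_k\to\nabla u(t)$ and $h_k\to e^{\partial_tu(t)}$ uniformly on $X$. If $f,g$ are locally Hölder, then $u(t)$ is $C^2$ in the interior and*
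$$\partial_tu=\log\det D^2u+\log g(\nabla u)-\log f.$$

**Remark 1.6.** The contraction rate has the optimal order. Under (1.1), a coordinate function $\phi=x_1$ satisfies $\int\phi(\phi-Q\phi)\,d\mu=\varepsilon\int\partial_{11}v\,d\nu\le C\varepsilon$. So $Q$, the differential of $\mathcal S$ at its fixed point, has a nonconstant eigenfunction with eigenvalue at least $1-C\varepsilon$. We do not claim optimal Hölder exponents or optimal off-diagonal decay.

**Prior results.** Uniform regularity of the fixed point is studied in [1] and, by variational methods, in [17, 11]. For $\varepsilon=0$, the interior theory of the linearized Monge–Ampère equation is due to Caffarelli and Gutiérrez [7]. See [18] for a parabolic version and [12] for recent global estimates in divergence form. We know of no earlier counterpart for $\varepsilon>0$.

Birkhoff's theorem shows that $\mathcal S$ contracts Hilbert's metric by a factor $1-e^{-C/\varepsilon}$ [16]. The closest work to Theorem 1.3 is that of Chizat, Delalande and Vaškevičius [10]. They obtain the factor $1-c\varepsilon^2$ for the dual gap with bounded densities, and $1-c\varepsilon$ in log-concave cases. These bounds concern an integral quantity along one orbit. Carlier and Laborde [9] proved Lipschitz dependence on the marginals for fixed $\varepsilon$. Berman [3] identified the limit of the iterates for smooth data on closed manifolds and left the case with boundary open; see also [13]. Kitagawa [20] solved the limit equation for regular data on uniformly convex domains.

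**Main idea of the proof of Theorem 1.1:**

- Prékopa's theorem gives a Poincaré inequality, with the correct scaling, on every convex subset of $X$. This use of Prékopa's theorem comes from [14, 10], and its localization is related to [21].
- A four-point inequality shows that $\delta$ is a quasi-distance above scale $\varepsilon$, up to the boundary. It is an entropic form of Caffarelli's engulfing property [6, 19].
- The lack of a pointwise bound on $D^2v$ is overcome by a Hardy inequality along rays. It plays the role of the cutoff Sobolev inequality of Barlow and Bass [2].
- With these tools we adapt the weighted energy and logarithmic arguments of Nash and Moser [22, 15] to discrete time.

**Organization of the paper:** Section 2 treats the algorithm and the global estimates. Section 3 contains the geometry, and Section 4 the local energy estimates. Theorem 1.1 is proved in Section 5 and the other statements in Section 6.

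## 2. Sinkhorn's algorithm as a Markov chain

We write $A\asymp B$ when $cA\le B\le CA$. We denote by $\mathbb E_x,\operatorname{Var}_x$ the mean and variance under $\varrho(x,\cdot)\nu$, and by $\mathbb E_y,\operatorname{Var}_y$ those under $\varrho(\cdot,y)\mu$.

This section uses only the assumptions of Theorem 1.3. Adding $L|x|^2/2$ to $b$ and to the $u_k$ does not change the algorithm. We may therefore assume that $b(\cdot,y)$ is convex and, after enlarging $L$, still $L$-Lipschitz.

For $k\ge1$ let $\nu_k=e^{(v_k-v_{k-1})/\varepsilon}\nu$. This is a probability measure, and $(u_k,v_k)$ solves the Schrödinger system of $(\mu,\nu_k)$. Direct substitution gives
$$P_k^*h_{k-1}=\frac{d\nu}{d\nu_k},\qquad h_k=P_k\frac{d\nu}{d\nu_k}=Q_kh_{k-1}.\tag{2.1}$$
The Markov structure of the marginals was observed in [13]. What matters here is that all the $Q_k$ are self-adjoint on the same space $L^2(\mu)$.

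**Lemma 2.1.** *Let $S\subset X$ be a convex body, and let $U$ be $u$ minus an affine function, with $\operatorname{osc}_SU\le s$. Let $\psi$ be bounded. The following hold with $C=C(n,\lambda,\Lambda)$.*

*(a) If $\operatorname{osc}\psi\le s/\varepsilon$, then*
$$\min_a\int_S(\log Pe^\psi-a)^2d\mu\le C\frac s\varepsilon\int_S(\log Pe^\psi-P\psi)\,d\mu.$$

*(b) $\displaystyle\min_a\int_S(P\psi-a)^2d\mu\le C\frac s\varepsilon\int_S\operatorname{Var}_x\psi\,d\mu$.*

*(c) If $U$ is $s$-Lipschitz on $S$ for the norm with unit ball $S-S$, then for $0<r\le1$*
$$\int_S(P\psi)^2d\mu\le C\frac{rs}\varepsilon\int_S\operatorname{Var}_x\psi\,d\mu+\frac{C}{r^n\mu(S)}\Big(\int_S|P\psi|\,d\mu\Big)^2.$$

*Proof.* The function $U+\varepsilon\log Pe^{\sigma\psi}$ is jointly convex in $(x,\sigma)$. By Prékopa's theorem [24], marginals of log-concave functions are log-concave. Hence
$$\Theta(\sigma)=\log\int_Se^{-(U+\varepsilon\log Pe^{\sigma\psi})/s}dx$$
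is concave. Let $\rho$ be the probability measure proportional to $e^{-U/s}dx$ on $S$. Put $\kappa=\varepsilon/s$, $\Psi=\log Pe^\psi$ and $a=\int\Psi\,d\rho$. The inequality $\Theta(1)-\Theta(0)\le\Theta'(0)$ reads
$$\log\int e^{-\kappa(\Psi-a)}d\rho\le\kappa\int(\Psi-P\psi)\,d\rho .$$
Since $\kappa|\Psi-a|\le1$, the left side is at least $\frac{\kappa^2}6\int(\Psi-a)^2d\rho$. As $\Psi\ge P\psi$ and $\rho\asymp\mu|_S/\mu(S)$, we get (a). Applying (a) to $\sigma\psi$ and letting $\sigma\to0$ gives (b).

For (c), use John's lemma to choose affine coordinates with $B_1\subset S\subset B_n$. The Voronoi cells in $S$ of a maximal $r$-separated subset are convex and have measure at least $cr^n\mu(S)$. On each of them $U$ oscillates by at most $Crs$. Apply (b) on each cell and sum. ∎

**Proposition 2.2.** *Let $\varepsilon\le1$, and let $\nu_1,\dots,\nu_j$ be arbitrary probability measures on $Y$. With $t=j\varepsilon$,*
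$$|p_j-1|\le C\min(1,t)^{-n}e^{-ct}.$$

*Proof.* For $\psi\ge0$, the function $\log P\psi$ is $2L/\varepsilon$-Lipschitz. Balls of radius $\varepsilon$ centred in $X$ have $\mu$-measure at least $c\varepsilon^n$. Thus
$$\|P\psi\|_\infty\le C\varepsilon^{-n}\|\psi\|_{L^1(\nu)},\tag{2.2}$$
which settles $j=1$.

Next, $\int\operatorname{Var}_x(P^*\phi)\,d\mu\le\|\phi\|_2^2-\|Q\phi\|_2^2$. Lemma 2.1(c) with $S=X$ therefore gives
$$\|Q\phi\|_2^2\le\frac{Cr}\varepsilon\big(\|\phi\|_2^2-\|Q\phi\|_2^2\big)+Cr^{-n}\|\phi\|_1^2 .$$
Let $\|\phi\|_1\le1$ and $E_j=\|Q_j\cdots Q_1\phi\|_2^2$. This sequence is nonincreasing, and $E_1\le C\varepsilon^{-n}$. For $j\varepsilon\le1$, sum the last inequality over the steps from $j$ to $2j$, with $r=\kappa j\varepsilon$:
$$E_{2j}\le C\kappa E_j+C(\kappa j\varepsilon)^{-n}.$$
Choosing $C\kappa\le2^{-n-1}$ and iterating, we find $E_j\le C\min(1,j\varepsilon)^{-n}$.

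This bounds the $L^1\to L^2$ norm of every product of $j$ factors. The adjoint is a product of the same kind, so the $L^2\to L^\infty$ norm has the same bound. Splitting a product in two gives $p_j\le C\min(1,t)^{-n}$.

Finally, Lemma 2.1(b) gives $\|Q\phi\|_2^2\le(1+c\varepsilon)^{-1}\|\phi\|_2^2$ when $\int\phi\,d\mu=0$. For $t\ge3$, split the product into three nearly equal blocks and use this on the middle one. ∎

## 3. Preliminaries on the detachment

We return to the quadratic cost and assume (1.1). Define
$$D(x,y)=u(x)+u^*(y)-\langle x,y\rangle,\qquad u^*(y)=\max_X(\langle\cdot,y\rangle-u).$$
The function $D$ is nonnegative and convex in each variable, and
$$\langle x-x',y-y'\rangle=D(x,y')+D(x',y)-D(x,y)-D(x',y').\tag{3.1}$$
Each $D(\cdot,y)$ has a zero in $X$. Each $D(x,\cdot)$ vanishes at $\nabla u(x)=\mathbb E_x y\in Y$, and $\delta(x,x')=D(x',\nabla u(x))$.

Define the sections $S(y,s)=\{x\in X:D(x,y)\le s\}$ and $S^*(x,s)=\{y\in Y:D(x,y)\le s\}$. Dilating about a zero gives, for $A\ge1$,
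$$|S(y,As)|\le A^n|S(y,s)|,\qquad |S^*(x,As)|\le A^n|S^*(x,s)|.\tag{3.2}$$
Hence $\int e^{-D(x,y)/\varepsilon}d\mu(x)\asymp|S(y,\varepsilon)|$. With $J=1+D/\varepsilon$, it follows that
$$\varrho(x,y)\asymp\frac{e^{-D(x,y)/\varepsilon}}{|S(y,\varepsilon)|},\qquad \mathbb E_yJ^N\le C_N.\tag{3.3}$$

**Lemma 3.1.** *There is $C_1\ge1$ such that, for compact $A\subset X$,*
$$|A|\le C\,|\{y\in Y:D(x,y)\le C_1\varepsilon\text{ for some }x\in A\}|.$$
*The same holds with the variables exchanged.*

*Proof.* By the marginal constraints, it suffices to show that $\{D\le C_1\varepsilon\}$ has conditional probability at least $c$, given either variable. Given $y$, this follows from (3.3).

Given $x$, let $T$ be the convex set on which $\langle x,\cdot\rangle-v$ is within $\varepsilon$ of its maximum over $Y$. As in (3.3), the conditional density is comparable to $1/|T|$ on $T$. Let $T'$ be the concentric half of the John ellipsoid of $T$; it has probability at least $c$. Each $y\in T'$ is the centre of an ellipsoid in $T$ of volume at least $c|T|$. Jensen's inequality on that ellipsoid gives, for all $x'$,
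$$e^{(u(x')-u(x))/\varepsilon}=\mathbb E_xe^{\langle x'-x,\cdot\rangle/\varepsilon}\ge c\,e^{\langle x'-x,y\rangle/\varepsilon}.$$
Maximizing over $x'$ shows that $D(x,y)\le C_1\varepsilon$. ∎

**Lemma 3.2** (Four-point inequality). *There is $K\ge1$ such that, for all $x,x_0\in X$ and $y,y_0\in Y$,*
$$D(x,y)\le K\big(D(x,y_0)+D(x_0,y_0)+D(x_0,y)+\varepsilon\big).\tag{3.4}$$
*Moreover, $|S(y_0,s)|\asymp|S^*(x_0,s)|$ if $s\ge\max(\varepsilon,D(x_0,y_0))$.*

*Proof.* Take coordinates with $x_0=y_0=0$ and fix such an $s$. Put $C_2=2C_1+2$, $A=S(0,s)$ and $B=S^*(0,C_2s)$. For (3.4), it suffices to prove $D\le Cs$ on $A\times B$.

Suppose $x\in\frac12A$ and $D(x,y)\le C_1\varepsilon$. Since $D(\cdot,y)-D(\cdot,0)$ is affine,
$$D(0,y)=D(0,0)+2D(x,y)-2D(x,0)-D(2x,y)+D(2x,0)\le C_2s.$$
Thus $y\in B$, and Lemma 3.1 gives $|A|\le C|B|$. Exchanging the variables and using (3.2), we obtain $|A|\asymp|B|\asymp|S^*(0,s)|$.

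Let $F(x,y)=(C_2+1)s-\langle x,y\rangle$. By (3.1), $0\le D\le F\le D+Cs$ on $A\times B$. Let $A'$ be the concentric half of the John ellipsoid of $\frac12A$. Then $|A'|\ge c|A|$ and $A'+c(A-A)\subset A$. Let $B'$ be the set of $y$ with $D(x,y)\le C_1\varepsilon$ for some $x\in A'$. By the previous paragraph and Lemma 3.1, $B'\subset B$ and $|B'|\ge c|B|$.

For $y\in B'$, the affine function $F(\cdot,y)$ is nonnegative on $A$ and at most $Cs$ at a point of $A'$. Since $A'+c(A-A)\subset A$, it is at most $Cs$ on all of $A$.

Now fix $x\in A$. The affine function $F(x,\cdot)$ lies in $[0,Cs]$ on $B'$. In coordinates where $B_1\subset B\subset B_n$, the slab containing $B'$ must have width at least $c$. So the slope of $F(x,\cdot)$ is at most $Cs$, and $F(x,\cdot)\le Cs$ on $B$. ∎

In particular,
$$\delta(x',x)\le K(\delta(x,x')+\varepsilon),\qquad \delta(x,x'')\le K(\delta(x,x')+\delta(x',x'')+\varepsilon).$$
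By (3.2) and (3.4), for $s\ge\varepsilon$ the volumes $V(x,s)$ and $V(x',s)$ differ by a factor at most $C(1+\delta(x,x')/s)^n$. Likewise $|S(y,\varepsilon)|$ and $V(x,\varepsilon)$ differ by a factor at most $CJ(x,y)^n$. We use these facts without further mention.

**Lemma 3.3.** *Let $\alpha=1/K$ and $\beta_0=\alpha/(1+\alpha)$.*

*(a) If $D(x,y)=0$ and $r\in[0,1]$, then $D(x,y+r(y'-y))\le K\varepsilon+r^{1+\alpha}D(x,y')$. The same holds with the variables exchanged.*

*(b) The kernel $q$ of $Q$ satisfies*
$$c\,e^{-C\delta(x,x')/\varepsilon}\le V(x,\varepsilon)\,q(x,x')\le Ce^{-c\delta(x,x')/\varepsilon}.$$

*(c) If $\varepsilon\le1$, then $\mathbb E_x|y-\nabla u(x)|^2\le C\varepsilon^{2\beta_0}$ and $\|\nabla u\|_{C^{\beta_0}(X)}\le C$. Here $C$ may depend on $X,Y$.*

*Proof.* (a) We follow the classical passage from engulfing to $C^{1,\alpha}$ regularity. Put $y_r=y+r(y'-y)$ and $\theta(r)=D(x,y_r)$, and choose $x_r$ with $D(x_r,y_r)=0$. The affine function $r'\mapsto D(x,y_{r'})-D(x_r,y_{r'})$ touches $\theta$ from below at $r$. So $r\theta'-\theta=D(x_r,y)$ almost everywhere. By (3.4), $\theta\le K(D(x_r,y)+\varepsilon)$, which gives $r\theta'\ge(1+\alpha)\theta-\varepsilon$. Therefore $(\theta-K\varepsilon)r^{-1-\alpha}$ is nondecreasing.

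(b) We have $q(x,x')=\int\varrho(x,y)\varrho(x',y)\,d\nu(y)$. For the upper bound use (3.3), the inequality $\delta(x,x')\le K(D(x,y)+D(x',y)+\varepsilon)$, and $|S^*(x,\varepsilon)|\asymp V(x,\varepsilon)$. For the lower bound integrate only over $S^*(x,\varepsilon)$, where $D(x',y)\le K(\delta(x,x')+2\varepsilon)$.

(c) Fix $x,y$, and put $s=D(x,y)+\varepsilon$ and $r=\min(1,s^{1/(1+\alpha)})$. For $a\in x+r(X-x)$, part (a) gives $D(a,\nabla u(x))\le Cs$, and then (3.4) gives $D(a,y)\le Cs$. By (3.1), $|\langle a-x,y-\nabla u(x)\rangle|\le Cs$. Since $X$ contains a ball,
$$|y-\nabla u(x)|\le C(D(x,y)+\varepsilon)^{\beta_0}.\tag{3.5}$$
As $\varrho(x,y)\le Ce^{-D/2\varepsilon}/|S^*(x,\varepsilon)|$, the second moment bound follows. Hence $|D^2u|\le C\varepsilon^{2\beta_0-1}$.

We conclude by distinguishing two scales, as in [1]. If $|x-x'|\le\varepsilon$, use the Hessian bound. Otherwise use (3.5) with $y=\nabla u(x')$, for which $D(x,y)\le C|x-x'|$. ∎

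## 4. Local energy estimates

Fix $y_0\in Y$, $s\ge\varepsilon$ and $N\in\mathbb R$; constants in this section may depend on $N$. Choose $\bar x$ with $D(\bar x,y_0)=0$ and define
$$d=D(\cdot,y_0),\quad d^*=D(\bar x,\cdot),\quad W=(1+d/s)^N,\quad W^*=(1+d^*/s)^N,\quad \bar W(y)=\mathbb E_yW.$$
By (3.4), the ratio $(s+d(x))/(s+d^*(y))$ lies between $1/(CJ)$ and $CJ$. So $\mathbb E_yW^a\asymp(W^*)^a$ for each fixed real $a$. Put
$$\Sigma(y)=\operatorname{Var}_y\langle x,y-y_0\rangle,\qquad \Xi=W^*\,\frac{\varepsilon^2+\Sigma}{(s+d^*)^2}.$$

The law $\varrho(\cdot,y)\mu$ is comparable to a log-concave law. For log-concave laws, the fourth and second moments of affine functions are comparable, by Borell's inequality [4]. Therefore
$$\mathbb E_y\langle x-\nabla v(y),z\rangle^4\le C\big(\operatorname{Var}_y\langle x,z\rangle\big)^2\qquad\text{for all }z.\tag{4.1}$$
The expression $d(x)-D(x,y)-\langle x,y-y_0\rangle$ does not depend on $x$. This gives $\Sigma\le C(s+d^*)^2$, and so $\Xi\le CW^*$. Together with (4.1), it also gives $\mathbb E|d(x)-d(x')|^4\le C(\varepsilon^2+\Sigma)^2$ for independent $x,x'$ with law $\varrho(\cdot,y)\mu$. By the mean value theorem,
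$$|W(x)-W(x')|\le C\frac{W^*}{s+d^*}\big(J(x,y)+J(x',y)\big)^{|N|+1}|d(x)-d(x')| .$$
Taking third moments and using Hölder's inequality with (3.3), we obtain
$$\mathbb E_y\big[(W-\bar W)^2(W^{-1}+\bar W^{-1})\big]\le C\,\Xi(y).\tag{4.2}$$

In general $\Xi$ need not be bounded pointwise by $C(\varepsilon/s)W^*$. The next lemma is the substitute.

**Lemma 4.1** (Hardy inequality). *Let $\phi$ be bounded, $\psi=P^*\phi$, and $G(y)=\mathbb E_y[W(\phi-\psi(y))^2]$. For every $\kappa>0$,*
$$\int\psi^2\,\Xi\,d\nu\le\kappa\int G\,d\nu+C_\kappa\frac\varepsilon s\int\psi^2W^*d\nu .$$

*Proof.* We may replace $\nu$ by Lebesgue measure. The term $\varepsilon^2$ in $\Xi$ is bounded by the last integral. Let $r$ be small, to be chosen in terms of $\kappa$. If $\varepsilon>r^2s$, the claim follows from $\Xi\le CW^*$. So assume $\varepsilon\le r^2s$.

Starting from its outer endpoint, divide each ray of $Y$ issuing from $y_0$ into segments
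$$I=\{y_0+\sigma z:1-r\le\sigma\le1\}.$$
The polar Jacobian varies by a bounded factor on each segment. It therefore suffices to prove the inequality on $I$ with the measure $d\sigma$. Write $y=y_0+z$, $y'=y_0+(1-r)z$ and $m=s+d^*(y)$.

Choose $x$ with $D(x,y)=0$. Then $D(x,y_0)\le Cm$ by (3.4), and Lemma 3.3(a) gives
$$D(x,y')\le C(\varepsilon+r^{1+\alpha}m).\tag{4.3}$$
Also $d^*(y)\le K(d^*(y')+D(x,y')+\varepsilon)$, and $d^*$ increases along the ray. For small $r$ it follows that $s+d^*\asymp m$ on $I$. In particular, $W^*$ is constant on $I$ up to a bounded factor.

Let $w(\sigma)=v(y_0+\sigma z)$, so that $\Sigma=\sigma^2\varepsilon w''$ on $I$, and let $M=\int_Iw''d\sigma$. By (3.1),
$$rM=\langle y-y',\nabla v(y)-\nabla v(y')\rangle\le D(\nabla v(y),y')+D(\nabla v(y'),y).$$
Jensen's inequality gives $D(\nabla v(y),y)\le\mathbb E_yD\le C\varepsilon$, and likewise at $y'$. So (3.4) and (4.3) bound the right side by $C(\varepsilon+r^{1+\alpha}m)$. Since $\varepsilon\le r^2s$,
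$$M\le Cr^\alpha m.\tag{4.4}$$

Along $I$, the derivative $\psi'$ is $\varepsilon^{-1}$ times the conditional covariance of $\phi$ and $\langle\cdot,z\rangle$. By Cauchy–Schwarz and (4.1), $|\psi'|^2\le CGw''/(\varepsilon W^*)$. Therefore
$$(\operatorname{osc}_I\psi)^2\le\frac{CM}{\varepsilon W^*}\int_IG,\qquad \int_I\psi^2w''\le2M(\operatorname{osc}_I\psi)^2+\frac{2M}r\int_I\psi^2 .$$
Multiplying by $\varepsilon W^*/m^2$ and using (4.4), we find
$$\int_I\psi^2\frac{W^*\Sigma}{(s+d^*)^2}\le Cr^{2\alpha}\int_IG+\frac Cr\,\frac\varepsilon s\int_I\psi^2W^*.$$
Choose $r$ so that $Cr^{2\alpha}$ is a small multiple of $\kappa$. ∎

**Lemma 4.2.** *For bounded $\phi$ and $\psi=P^*\phi$,*
$$\int W(Q\phi)^2d\mu+\int W\operatorname{Var}_x\psi\,d\mu\le\Big(1+C\frac\varepsilon s\Big)\int W\phi^2d\mu.\tag{4.5}$$
*If also $\inf\phi>0$, then*
$$\int W\log Q\phi\,d\mu\ge\int W\log\ph\,d\mu+\int W(\log P\psi-P\log\psi)\,d\mu-C\frac\varepsilon s\int W\,d\mu.\tag{4.6}$$

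*Proof.* The left side of (4.5) equals $\int\bar W\psi^2d\nu$. For each $y$, Young's inequality and (4.2) give
$$\mathbb E_y[W\phi^2]=\bar W\psi^2+2\psi\,\mathbb E_y[(W-\bar W)(\phi-\psi)]+G\ge\bar W\psi^2+\tfrac12G-C\psi^2\Xi .$$
Integrate in $\nu$ and absorb the last term by Lemma 4.1. The remaining error is controlled by $W^*\psi^2\le C\,\mathbb E_y[W\phi^2]$, which is Cauchy–Schwarz. This proves (4.5).

For (4.6), Jensen's inequality for the weight $W/\bar W$ gives
$$\bar W\log\psi\ge\mathbb E_y[W\log\phi]-\mathbb E_y[W\log(W/\bar W)]\ge\mathbb E_y[W\log\phi]-C\,\Xi.$$
The second step uses $\log a\le a-1$ and (4.2). Lemma 4.1 with $\phi=1$ gives $\int\Xi\,d\nu\le C\frac\varepsilon s\int W\,d\mu$. Integrate in $\nu$, noting that $\int\bar W\log\psi\,d\nu=\int W\,P\log\psi\,d\mu$. ∎

## 5. Proof of Theorem 1.1

Admissibility gives $|D_{i+1}-D_i|\le\Lambda\varepsilon$. With (3.4), this shows that
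$$s+\delta_i\asymp s+\delta_l,\qquad V_i(x,s)\asymp V_l(x,s)\qquad\text{if }s\ge\max(1,|i-l|)\,\varepsilon.\tag{5.1}$$
So in parts 1 and 2 we may use $\delta=\delta_1$ and $V=V_1$. Consecutive subsequences and reversals of an admissible sequence are admissible. Fix $x_0\in X$, and put $y_0=\nabla u_1(x_0)$ and $d_i=D_i(\cdot,y_0)$. Thus $d_1=\delta(x_0,\cdot)$.

**Step 1: the upper bound.** Let $\phi_i=p_i(\cdot,x_0)$, so that $\phi_i=Q_i\phi_{i-1}$ and $\int\phi_i\,d\mu=1$. For large $N$ put
$$W_{i,s}=(1+d_i/s)^N,\qquad \mathcal D_i=\int\operatorname{Var}_x(P_i^*\phi_{i-1})\,d\mu .$$
Since $1\le W_{i,s}\le(1+C_N\varepsilon/s)W_{i-1,s}$, inequality (4.5) yields
$$\int W_{i,s}\phi_i^2\,d\mu+\mathcal D_i\le\Big(1+C_N\frac\varepsilon s\Big)\int W_{i-1,s}\phi_{i-1}^2\,d\mu .\tag{5.2}$$
Take $A=2C_N\ge1$ and $F_j=\int W_{j,Aj\varepsilon}\,\phi_j^2\,d\mu$. With $t=j\varepsilon$ and $s=At$, iteration gives
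$$\int W_{i,s}\phi_i^2\,d\mu\le2F_j\quad(j\le i\le2j),\qquad \sum_{j<i\le2j}\mathcal D_i\le2F_j.\tag{5.3}$$

Choose $i\in(j,2j]$ with $\mathcal D_i\le2F_j/j$, and let $S=\{d_i\le s\}$. Then $\mu(S)\ge cV(x_0,t)$. For $x,a,a'\in S$, (3.1) and (3.4) give $|\langle\nabla u_i(x)-y_0,a-a'\rangle|\le Cs$. So Lemma 2.1(c) applies with $U=d_i$:
$$\int_S\phi_i^2\,d\mu\le CArF_j+\frac C{r^nV(x_0,t)}.$$
On $S$ we have $W_{i,2s}\le2^N$, and outside $S$ we have $W_{i,2s}\le(3/4)^NW_{i,s}$. Applying (5.2) from $i$ to $2j$, with $2s$ in place of $s$, we get
$$F_{2j}\le\big(4(3/4)^N+C2^NAr\big)F_j+\frac{C_{N,r}}{V(x_0,t)}.$$
For large $N$ and then small $r$, volume doubling turns this into
$$V(x_0,2t)F_{2j}\le\tfrac12V(x_0,t)F_j+C_N.$$
Lemma 3.3(b) gives $V(x_0,\varepsilon)F_1\le C_N$. Induction over powers of $2$, together with (5.3), proves for every $j$ that
$$\int\big(1+\delta(x_0,x)/t\big)^Np_j(x,x_0)^2\,d\mu(x)\le\frac{C_N}{V(x_0,t)}.\tag{5.4}$$

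For $j\ge2$, split $Q_j\cdots Q_1$ into two nearly equal blocks. Apply (5.4) to the first block and to the reversal of the second. Cauchy–Schwarz and the quasi-triangle inequality give
$$p_j(x,x')\le C_N\big(V(x,t)V(x',t)\big)^{-1/2}\big(1+\delta(x,x')/t\big)^{-N/2}.$$
Since $N$ is arbitrary, part 1 follows by comparing the two volumes. The case $j=1$ is Lemma 3.3(b).

By doubling, $p_j(x,\cdot)\mu$ and $p_j(\cdot,x)\mu$ give mass at most $C_NR^{-N}$ to $\{\delta(x,\cdot)>Rt\}$. We call this the tail bound.

**Step 2: the lower bound.** Fix $R$ and write $V=V(x_0,t)$. It suffices to show that $p_j(x,x_0)\ge c_R/V$ when $\delta(x_0,x)\le Rt$.

For $j$ below any fixed bound, this follows by iterating Lemma 3.3(b), with all intermediate points in $\{\delta(x_0,\cdot)\le t\}$. So we may assume $j\ge M$, where $M\ge3$ will be chosen in terms of $R$. Put $m=\lfloor j/3\rfloor$.

For $m\le i\le j$, part 1 gives $Vp_i(\cdot,x_0)\le C_0$. Combined with the tail bound, this gives constants $R_0,c_1$ and sets
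$$E_i\subset\{\delta(x_0,\cdot)\le R_0t\},\qquad \mu(E_i)\ge c_1V,\qquad Vp_i(\cdot,x_0)\ge c_1\ \text{ on }E_i.$$
Now define
$$\phi_i=e^{-M}+(1-e^{-M})\,Vp_i(\cdot,x_0)/C_0\in[e^{-M},1].$$
These functions again satisfy $\phi_i=Q_i\phi_{i-1}$.

Use (4.6) with $s=t$ and $W_i=(1+d_i/t)^{-n-1}$. We have $\int W_i\,d\mu\le CV$ and $|W_i-W_{i-1}|\le C(\varepsilon/t)W_i$. Put $\psi_i=P_i^*\phi_{i-1}$. Summing over $m<i\le2m$, and using $-M\le\log\phi_i\le0$, we obtain
$$\sum_{m<i\le2m}\int W_i\,(\log P_i\psi_i-P_i\log\psi_i)\,d\mu\le CMV .$$
Fix an index $i$ whose term is at most $CMV\varepsilon/t$.

Let $S=\{d_i\le At\}$, with $A\ge1$ large enough that $E_i\subset S$. Since $\operatorname{osc}\log\psi_i\le M\le At/\varepsilon$, Lemma 2.1(a) applies to $\log\psi_i$. It gives a number $a$ with
$$\int_S(\log\phi_i-a)^2d\mu\le C_AMV.$$
On $E_i$ we have $|\log\phi_i|\le C$, so $|a|\le C_A\sqrt M$. Hence $\int_S|\log\phi_i|\,d\mu\le C_A\sqrt M\,V$.

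Let $\tilde p$ be the kernel of $Q_j\cdots Q_{i+1}$, which has at least $m$ factors. Let $\delta(x_0,x)\le Rt$. By Step 1, $\tilde p(x,\cdot)\le C_R/V$. If $A=A(R)$ is large, $\tilde p(x,\cdot)\mu$ gives mass at most $1/4$ to $X\setminus S$. By Jensen's inequality,
$$-\log\phi_j(x)\le\int\tilde p(x,\cdot)\,|\log\phi_i|\,d\mu\le C_R\sqrt M+\frac M4\le\frac M2,$$
provided $M=M(R)$ is large. Thus $Vp_j(x,x_0)\ge C_0(e^{-M/2}-e^{-M})$, which proves part 2.

**Step 3: decay of oscillation.** Assume $\operatorname{osc}\phi_0=1$ and fix $x$. Let $\omega(s)$ be the oscillation of $\phi_l(x')$ over the cylinder
$$\{(l,x'):0\le l\le j,\ (j-l)\varepsilon\le s,\ \delta_j(x,x')\le s\}.$$
Then $\omega\le1$. For $\varepsilon\le s\le t/3$ put $m=j-\lceil2s/\varepsilon\rceil\ge0$.

Every value in the cylinder is the mean of $\phi_m$ under a kernel whose duration lies in $[s,3s]$. By part 2 and (5.1), all these kernels dominate one common measure of mass $c_2>0$. By the tail bound, each gives mass at most $CR^{-3}$ to $\{\delta_j(x,\cdot)>Rs\}$. Cancelling the common part, we get for $A\ge3$
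$$\omega(s)\le(1-c_2)\,\omega(As)+C\sum_{i\ge1}A^{-3i}\omega(A^{i+1}s).$$
Choose $A$ with $C\sum_{i\ge1}A^{1-2i}\le c_2/2$. Then choose $\beta\in(0,1]$ with $(1-c_2)A^\beta+c_2/2\le1$.

The bound $\omega(s)\le(3s/t)^\beta$ is trivial for $s\ge t/3$. By the last display, it holds at $s\ge\varepsilon$ as soon as it holds at all scales at least $As$. So it holds for all $s\ge\varepsilon$, which is part 3. ∎

## 6. Proofs of the remaining results

We first put Theorem 1.1(3) in Euclidean form. For $\varepsilon\le1$ and all sufficiently small $\beta>0$,
$$[Q_j\cdots Q_1\phi]_{C^\beta(X)}\le C\min(1,j\varepsilon)^{-2\beta}\operatorname{osc}\phi .\tag{6.1}$$
For $|x-x'|\ge\varepsilon^2$ this follows from $\delta(x,x')\le C|x-x'|$. For $|x-x'|\le\varepsilon^2$ it follows from $|\nabla Q\phi|\le C\varepsilon^{-1}\operatorname{osc}\phi$.

**Proof of Theorem 1.3.** The first estimate follows from (2.1), Proposition 2.2 and $\int h_0\,d\mu=1$.

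For the second, let $\phi_k$ be the derivative of $u_k$ along a segment of initial data. Then
$$\phi_{k+1}=P_{k+1}P_k^*\phi_k,\qquad P_k^*\phi=\frac{P_{k+1}^*(h_k\phi)}{P_{k+1}^*h_k}.$$
This recursion is Markov, so it preserves constants and does not increase oscillation. For positive solutions, Jensen's inequality and (2.1) give
$$\log\phi_{k+1}\ge Q_{k+1}\log(h_k\phi_k)-P_{k+1}\log P_{k+1}^*h_k\ge Q_{k+1}\log(h_k\phi_k)-\log h_{k+1}.$$
That is,
$$\log(h_{k+1}\phi_{k+1})\ge Q_{k+1}\log(h_k\phi_k).\tag{6.2}$$

Take $m=\lceil T/\varepsilon\rceil$, where $T$ is a large constant. By the first estimate, $|\log h_k|\le1/40$ for $k\ge m$. By Proposition 2.2, the kernel of $Q_{2m}\cdots Q_{m+1}$ is at least $1/2$.

If $\phi_m$ is not constant, normalize it affinely to have minimum $1$ and maximum $2$. Replacing it by $3-\phi_m$ if necessary, assume $\mu(\phi_m\ge3/2)\ge1/2$. Iterating (6.2) gives
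$$\log\phi_{2m}\ge\tfrac14\log\tfrac32-\tfrac1{20}\ge\tfrac1{20}.$$
Since $\phi_{2m}\le2$, we conclude that $\operatorname{osc}\phi_{2m}\le\frac{19}{20}\operatorname{osc}\phi_0$.

The choice of $T$ does not depend on the initial datum. Integrating along the segment shows that $\mathcal S^{2m}$ contracts oscillation by the factor $19/20$. Iterating this proves the theorem. ∎

**Proof of Theorem 1.2.** Theorem 1.3 gives $h_k\le C\tau^{-n}$. With the roles of $\mu$ and $\nu$ exchanged, it gives $d\nu_k/d\nu\le C\tau^{-n}$ for $k\ge2$. The same bound holds for $k=1$, because $d\nu_1/d\nu$ has integral one and its logarithm is $C/\varepsilon$-Lipschitz. Now (2.1) gives $h_k\ge c\tau^n$ for $k\ge1$, and $d\nu_k/d\nu\ge c\tau^n$ for $k\ge2$. This proves (1.2).

Let $k\ge\max(4,t_0/\varepsilon)$ and $m=\lfloor k/2\rfloor$. Since $u_{i+1}-u_i=\varepsilon\log h_i$, the sequence $(\nu_i)_{i\ge m}$ is admissible, with $\lambda,\Lambda$ replaced by constants depending on $t_0$. Lemma 3.3(c) bounds $\nabla u_k$ in $C^{\beta_0}(X)$. By (2.1), (6.1) and Theorem 1.3,
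$$\|h_k-1\|_{C^\beta(X)}\le C\|h_m-1\|_\infty\le Ce^{-ck\varepsilon}.$$
Summing the increments $\varepsilon\log h_i$ shows that $u_k$ converges to a fixed point $u_\infty$, with $\|u_k-u_\infty\|_\infty\le Ce^{-ck\varepsilon}$. Interpolation with the $C^{1,\beta_0}$ bound gives the $C^{1,\beta}$ estimate for $\beta<\beta_0$, with a smaller $c$. ∎

**Proof of Theorem 1.4.** Let $\varepsilon>0$, and join the two pairs by a segment $(f_\theta,g_\theta)$, which satisfies (1.1). By Proposition 2.2, $I-Q$ is invertible on $C(X)/\mathbb R$, with inverse $\sum_jQ^j$. The implicit function theorem shows that the potential is $C^1$ in $\theta$ and that, modulo constants,
$$\dot u=\varepsilon\sum_{j\ge0}Q^jP\psi,\qquad \psi=\dot g/g_\theta-P^*(\dot f/f_\theta).$$
The function $\psi$ has mean zero, and $\|\psi\|_p\le C(\|\dot f\|_p+\|\dot g\|_p)$.

Put $t_j=(j+1)\varepsilon$ and $\tau_j=\min(1,t_j)$. By (2.2), Proposition 2.2 and Jensen's inequality,
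$$\|Q^jP\psi\|_\infty\le C\tau_j^{-n/p}e^{-ct_j}\|\psi\|_p .$$
For $j\ge1$, apply (6.1) to the last $\lceil j/2\rceil$ factors. For $j=0$, use $|\nabla P\psi|\le C\varepsilon^{-1}P|\psi|$. In both cases,
$$\|Q^jP\psi\|_{C^\beta}\le C\tau_j^{-n/p-2\beta}e^{-ct_j}\|\psi\|_p.$$
If $n/p+2\beta<1$, summation gives $\|\dot u\|_{C^\beta}\le C\|\psi\|_p$ uniformly in $\varepsilon$. Integrate in $\theta$.

The case $\varepsilon=0$ follows by passing to the limit. Indeed, the potentials are equi-Lipschitz and converge, modulo constants, to the Brenier potential [23]. ∎

**Proof of Corollary 1.5.** By Laplace's method, $u_1\to u_0^{**}$ uniformly as $\varepsilon\to0$. By (1.2), $\|u_k-u_1\|_\infty\le Ct\log(1/t)$ for $t=k\varepsilon\le1/2$.

Interpolate the iterates linearly in time. By Theorems 1.1(3) and 1.2, $\nabla u_k$ and $\log h_k$ are equi-Hölder in $(t,x)$ for $t\ge t_0$. Along a subsequence they converge to $\nabla u$ and $\partial_tu$, for a function $u$ with the stated continuity properties and $u(0)=u_0^{**}$.

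The plan $\pi_k$ defined by $(u_k,v_k)$ has marginals $h_k\mu$ and $\nu$. For $k\varepsilon\ge t_0$, it is bounded by $C$ times the entropic plan of $(\mu,\nu_k)$. So Lemma 3.3(c) gives $\int|y-\nabla u_k(x)|^2d\pi_k\to0$. Hence $(\nabla u)_\#(e^{\partial_tu}\mu)=\nu$.

Let $\tilde u$ be another solution. Suppose $u-\tilde u-\kappa t$ has a positive maximum on $[0,T]\times X$ for some $\kappa>0$, attained at a time $t_*>0$. At that time, $\partial_tu\ge\partial_t\tilde u+\kappa$ at every maximum point. So $\partial_tu>\partial_t\tilde u$ on $A=\{u-\tilde u\ge\max(u-\tilde u)-\eta\}$ when $\eta$ is small.

By convexity, if $x\in A$ and $\nabla\tilde u(x')=\nabla u(x)$, then $x'\in A$. Thus
$$\int_Ae^{\partial_tu}d\mu\le\nu(\nabla u(A))\le\int_Ae^{\partial_t\tilde u}d\mu,$$
which is impossible because $\mu(A)>0$. Hence $u\le\tilde u$, and by symmetry $u=\tilde u$. Uniqueness also gives convergence of the whole family.

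Finally, $u(t)$ is the Brenier potential between the densities $e^{\partial_tu}f$ and $g$. If $f,g$ are locally Hölder, both densities are locally Hölder and bounded above and below on convex domains. For such data, Caffarelli's theorem [5, 8] states that the potential is $C^{2,\gamma}$ in the interior for some $\gamma>0$ and solves the Monge–Ampère equation pointwise. ∎

## References

1. S. Baasandorj, S. Di Marino, A. Gerolin, *$C^{1,\alpha}$-regularity for Schrödinger potentials of Shannon-entropy regularized Optimal Transport*, arXiv:2506.09302.
2. M. Barlow, R. Bass, *Stability of parabolic Harnack inequalities*, Trans. Amer. Math. Soc. 356 (2004).
3. R. Berman, *The Sinkhorn algorithm, parabolic optimal transport and geometric Monge–Ampère equations*, Numer. Math. 145 (2020).
4. C. Borell, *Convex measures on locally convex spaces*, Ark. Mat. 12 (1974).
5. L. Caffarelli, *The regularity of mappings with a convex potential*, J. Amer. Math. Soc. 5 (1992).
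6. L. Caffarelli, *Boundary regularity of maps with convex potentials*, Comm. Pure Appl. Math. 45 (1992).
7. L. Caffarelli, C. Gutiérrez, *Properties of the solutions of the linearized Monge–Ampère equation*, Amer. J. Math. 119 (1997).
8. L. Caffarelli, *Interior $W^{2,p}$ estimates for solutions of the Monge–Ampère equation*, Ann. of Math. 131 (1990).
9. G. Carlier, M. Laborde, *A differential approach to the multi-marginal Schrödinger system*, SIAM J. Math. Anal. 52 (2020).
10. L. Chizat, A. Delalande, T. Vaškevičius, *Sharper exponential convergence rates for Sinkhorn's algorithm in continuous settings*, arXiv:2407.01202.
11. X. Cheng, L. Koch, H. Xiao, *Global regularity and sparsity for regularised optimal transport*, arXiv:2610.01928.
12. G. Cui, C. Gu, N. Q. Le, L. Wang, B. Zhou, *Global Hölder estimates for linearized Monge–Ampère equations in divergence form with applications to dual semigeostrophic equations and periodic homogenization*, arXiv:2610.02071.
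13. N. Deb, Y.-H. Kim, S. Pal, G. Schiebinger, *Wasserstein mirror gradient flow as the limit of the Sinkhorn algorithm*, arXiv:2307.16421.
14. A. Delalande, *Nearly tight convergence bounds for semi-discrete entropic optimal transport*, AISTATS 2022.
15. E. Fabes, D. Stroock, *A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash*, Arch. Rational Mech. Anal. 96 (1986).
16. J. Franklin, J. Lorenz, *On the scaling of multidimensional matrices*, Linear Algebra Appl. 114/115 (1989).
17. R. Gvalani, L. Koch, *Sparsity and uniform regularity for regularised optimal transport*, arXiv:2601.05130.
18. Q. Huang, *Harnack inequality for the linearized parabolic Monge–Ampère equation*, Trans. Amer. Math. Soc. 351 (1999).
19. Y. Jhaveri, O. Savin, *On the regularity of optimal transports between degenerate densities*, arXiv:2105.04312.
20. J. Kitagawa, *A parabolic flow toward solutions of the optimal transportation problem on domains with boundary*, J. Reine Angew. Math. 672 (2012).
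21. C. Letrouit, Q. Mérigot, *Gluing methods for quantitative stability of optimal transport maps*, arXiv:2411.04908.
22. J. Nash, *Continuity of solutions of parabolic and elliptic equations*, Amer. J. Math. 80 (1958).
23. M. Nutz, J. Wiesel, *Entropic optimal transport: convergence of potentials*, Probab. Theory Related Fields 184 (2022).
24. A. Prékopa, *On logarithmic concave measures and functions*, Acta Sci. Math. (Szeged) 34 (1973).
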